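\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Finiteness for minimal Hamiltonian circle actions]
{Finiteness for Hamiltonian circle actions with the minimal number of fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let the circle act on a closed connected symplectic $2n$-manifold in a Hamiltonian way with exactly $n+1$ fixed points. We show that, for each $n$, only finitely many integral cohomology rings, total Chern classes and diffeomorphism types occur. This was known for $n\le4$ from classification results. The proof applies products of shifted equivariant symplectic classes to the Floer cohomology of the real multiples of the moment map.
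\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge2$. A Hamiltonian circle action on $M$ has at least $n+1$ fixed points, and we call it \textit{minimal} if it has exactly $n+1$. Tolman \cite{To} began the study of the cohomology rings and Chern classes of such manifolds. They are automatically positive monotone, so the following is also the minimal case of a question of Konstantis, Sabatini and Zoller \cite[Question (E)]{KSZ}.

\begin{question}\label{question}
In a given dimension, are there only finitely many homotopy types, or even diffeomorphism types, of manifolds with a minimal Hamiltonian circle action?
\end{question}

In low dimensions the answer comes from classification. For $n\le2$ one gets only $\CP^n$, see \cite{Ka}. For $n=3$, Tolman \cite{To} found four possibilities for the ring and the Chern classes. They are realized by $\CP^3$, the quadric, and the Fano threefolds $V_5$ and $V_{22}$, see \cite{Mc}. For $n=4$, the ring and the Chern classes are those of $\CP^4$ by Godinho--Sabatini \cite{GS} and Jang--Tolman \cite{JT}. In higher dimensions there are results under extra assumptions on $c_1$ or on the weights \cite{Ha,Li}, and there are finiteness theorems for GKM$_3$ torus actions \cite{KSZ}. As far as we know, even a bound on $c_1^n$ was not available for any $n\ge5$ without such assumptions.

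We answer Question \ref{question} in every dimension. Write $S^1=\R/\Z$ and scale $\omega$ so that $x=[\omega]$ generates $H^2(M;\Z)$. Let $\mu$ be the moment map with minimum zero. Its values $a_i=\mu(p_i)$ at the fixed points are distinct, and we order them as $0=a_0<\dots<a_n$.

\begin{theorem}\label{main}
For each $n$ there is a constant $K$ such that every minimal Hamiltonian circle action in dimension $2n$ has the following properties.
\begin{enumerate}
\item The weights at $p_i$ can be labelled $w_{ij}$, $j\ne i$, so that each $(a_j-a_i)/w_{ij}$ is a positive rational number with numerator and denominator at most $K$.
\item $\left|\int_M c_k(M)\,x^{n-k}\right|\le K$ for $k=0,1,\dots,n$.
\end{enumerate}
\end{theorem}

The weights themselves are unbounded, already on $\CP^n$. Our constant is not effective, and we make no claim about actions with more fixed points.

\begin{corollary}\label{finite}
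In each dimension, the manifolds with a minimal Hamiltonian circle action have finitely many integral cohomology rings, total Chern classes and diffeomorphism types.
\end{corollary}

Lemma \ref{degree} uses the method of Cho and Kim \cite{CK}. They shift the equivariant symplectic class so that it vanishes on one critical level, and multiply such classes to remove the levels one by one. Since $x^n\neq0$, fewer than $n+1$ levels cannot suffice. We run a similar argument on the loop space, for the action functional of $\tau\mu$ with $\tau$ real. The symplectic class then becomes the connection of Seidel \cite{Se} and Liebenschutz-Jones \cite{LJ}, and counting levels produces chains of Floer trajectories through all the fixed points. The loop space picture goes back to Givental \cite{Gi}, and Lemma \ref{ratio} is a Floer version of the formula for shift operators in \cite{Ir}. The use of times at which the linearized flow almost returns to the identity is borrowed from Ginzburg and G\"urel \cite{GG}.

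Section \ref{background} recalls the facts we need from equivariant cohomology and Floer theory. Section \ref{products} studies products of shifted connections. Theorem \ref{main} is proved in Section \ref{proof}, and Section \ref{examples} contains examples.

\section{Equivariant symplectic classes and Floer cohomology}\label{background}

Until Section \ref{examples} all actions are minimal. Coefficients are rational unless stated otherwise, and all cohomological degrees are divided by two. Let $W_i$ be the multiset of weights at $p_i$, with signs such that $W_0$ is positive. The following facts are standard. The last one is the fixed point formula for the Todd genus.

\begin{proposition}[{\cite{Ha}, \cite[\S3]{To}}]\label{basic}
\begin{enumerate}
\item The point $p_i$ has exactly $i$ negative weights. Thus $M$ is homotopy equivalent to a complex with one cell in each dimension $0,2,\dots,2n$.
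\item The $a_i$ are integers, and $a_i\equiv a_j \pmod m$ if $p_i$ and $p_j$ lie in the same component of $M^{\Z_m}$.
\item $\sum_i\prod_{w\in W_i}(1-t^w)^{-1}=1$.
\end{enumerate}
\end{proposition}

We say that a function on a subset of $\{0,\dots,n\}$ \textit{has degree at most $k$} if it has the form $l\mapsto f(a_l)$ for a polynomial $f$ of degree at most $k$. Write $H^*(BS^1)=\Q[u]$, and let $\widetilde x$ be the equivariant symplectic class. We choose the sign of $u$ so that $\widetilde x|_{p_i}=a_iu$. The Chern roots at $p_i$ are then $-wu$, $w\in W_i$.

\begin{lemma}\label{degree}
If $P$ is a homogeneous symmetric polynomial of degree $k$, then $l\mapsto P(W_l)$ has degree at most $k$. If $P$ is the $k$-th elementary symmetric polynomial, then the coefficient of $a^k$ is $(-1)^k\gamma_k$, where $c_k(M)=\gamma_kx^k$. Moreover,
\begin{equation}\label{volume}
\int_Mx^n=\frac{a_1\cdots a_n}{\prod_{w\in W_0}w}.
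\end{equation}
\end{lemma}

\begin{proof}
The products $\prod_{l<k}(\widetilde x-a_lu)$, $0\le k\le n$, extend the basis $x^k$ of $H^*(M)$. By the Leray--Hirsch theorem they form a $\Q[u]$-basis of $H^*_{S^1}(M)$. So each equivariant characteristic class is a homogeneous polynomial in $\widetilde x$ and $u$, which gives the first two claims. For \eqref{volume}, apply the localization formula to $\prod_{l>0}(\widetilde x-a_lu)$.
\end{proof}

In particular, if $c_1(M)=Nx$, there is an integer $c$ with
\begin{equation}\label{sum}
\sum_{w\in W_i}w=c-Na_i\qquad(0\le i\le n).
\end{equation}
Comparing $i=0$ with $i=n$ gives $N\ge1$. Hence $M$ is monotone.

We use the Floer cohomology that is equivariant both for the given action, with parameter $u$, and for rotation of loops, with parameter $z$. The Novikov variable $q$ has degree $N$ and raises the action by one. Our conventions are those in which a small Hamiltonian gives its own Morse cohomology. The connection below was introduced for loop rotation in \cite{Se} and extended to torus actions in \cite{LJ}.

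\begin{theorem}[\cite{Se,LJ}]\label{floer}
Let $H$ be an invariant Hamiltonian on $M$ with nondegenerate one-periodic orbits. Its equivariant Floer cohomology is computed by a graded complex which is free on these orbits over the graded completion of $\Q[u,z,q^{\pm1}]$. The class $\widetilde x$ defines a chain map
\[
\nabla=zq\partial_q+\Phi .
\]
Here $\Phi$ is a module map of degree one, whose entries are weighted counts of solutions of Floer's equation for $H$, with almost complex structures parametrized by the Borel space. Continuation maps induce isomorphisms on cohomology, and these commute with $\nabla$.
\end{theorem}

Call $\tau\in\R$ a \textit{slope} if $\tau w\notin\Z$ for every weight $w$. The next statement is all that we will use from Floer theory.

\begin{corollary}\label{bases}
There are a graded $\Q[u,z,q^{\pm1}]$-module $\cH$ and a $\Q[u,z]$-linear operator $\nabla$ on $\cH$ of degree one, with $\nabla q=q(\nabla+z)$, such that for every slope $\tau$ the module $\cH$ has a homogeneous basis $e^\tau_0,\dots,e^\tau_n$ satisfying
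\[
\deg e_i^\tau=-\sum_{w\in W_i}\lfloor\tau w\rfloor,\qquad
\nabla e_i^\tau\in a_iu\,e_i^\tau+\sum_{d+\tau a_j>\tau a_i}\Q[u,z]\,q^de_j^\tau .
\]
\end{corollary}

\begin{proof}
Take $H=\tau\mu$. A component of the fixed set of its time-one map is a closed Hamiltonian $S^1$-manifold, so it contains some $p_i$. Since $\tau$ is a slope, it equals $\{p_i\}$. Thus the one-periodic orbits are the points $p_i$, and they are nondegenerate. Let $e_i^\tau$ be $p_i$ with its constant capping. It has action $\tau a_i$. The linearized flow is a sum of rotations, which gives the stated degree. All generators are even in the usual grading, so the differential vanishes.

The continuation maps between two slopes are therefore mutually inverse isomorphisms commuting with $\nabla$. In their entries, and in those of $\Phi$, the exponent of $q$ is bounded below by the energy estimate and above by the grading. So all these maps are defined over $\Q[u,z,q^{\pm1}]$, and we use them to identify the modules for different slopes. Finally, a nonconstant solution of Floer's equation strictly increases the action, while the constant solutions at $p_i$ contribute multiplication by $\widetilde x|_{p_i}=a_iu$.
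\end{proof}

\section{Products of shifted connections}\label{products}

Fix a slope $\tau$. We call the elements $E=q^de^\tau_j$ \textit{generators}, and define their \textit{action} and \textit{eigenvalue} by
\[
A(E)=d+\tau a_j,\qquad \lambda(E)=dz+a_ju .
\]
Different generators have different eigenvalues. For $E\ne E'$, let $c(E,E')$ be the coefficient of $E'$ in $\nabla E$, and draw an \textit{arrow} $E\to E'$ if it is nonzero. Arrows are preserved by multiplication by $q^{\pm1}$, and
\begin{equation}\label{arrow}
E\to E'\quad\Longrightarrow\quad A(E')>A(E),\quad \deg E'\le\deg E+1 .
\end{equation}

Let $E$ be a generator and $h\in\cH$. Choose $A_0$ below the actions of all terms of $h$, and consider
\[
\prod_{A_0\le A(E')<A(E)}\frac{\nabla-\lambda(E')}{\lambda(E)-\lambda(E')}\;h .
\]
As in \cite{CK}, the factors remove the lower levels one at a time, so all terms of the result have action at least $A(E)$. Let $\varphi_E(h)\in\Q(u,z)$ be the coefficient of $E$. It does not depend on $A_0$, and $\varphi_E\circ\nabla=\lambda(E)\varphi_E$. Also $\varphi_E(E)=1$, and $\varphi_E$ vanishes on all other generators of action at least $A(E)$. Descending induction on the action now gives
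\begin{equation}\label{path}
\varphi_E(E_0)=\sum_{E_0\to E_1\to\dots\to E_m=E}\ \prod_{s=0}^{m-1}\frac{c(E_s,E_{s+1})}{\lambda(E)-\lambda(E_s)} .
\end{equation}
We write $\varphi^\tau_i$ for the functional of $e_i^\tau$. That of $q^de_i^\tau$ is $\varphi_i^\tau\circ q^{-d}$.

\begin{lemma}\label{ratio}
For slopes $\sigma<\tau$ we have $\varphi_i^\sigma=\rho\,\varphi_i^\tau$, where, up to a nonzero constant,
\[
\rho=\prod_{w\in W_i}\ \prod_{m\in\Z,\ \sigma<m/|w|<\tau}(|w|u-mz)^{-\sgn w}.
\]
\end{lemma}

\begin{proof}
Put $\rho=\varphi_i^\sigma(e_i^\tau)$ and $\psi=\varphi_i^\sigma-\rho\varphi_i^\tau$. Then $\psi\circ\nabla=a_iu\,\psi$, and $\psi$ vanishes on $e_i^\tau$ and on all $\tau$-generators of large action. If $\psi\ne0$, a generator of maximal action on which it is nonzero must have eigenvalue $a_iu$. That generator is $e_i^\tau$, which is absurd. So $\varphi_i^\sigma=\rho\varphi_i^\tau$.

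By compactness it suffices to compute $\rho$ when $\sigma$ and $\tau$ are both close to a given $\theta\in\R$. Call $d+\theta a_j$ the $\theta$-action of $q^de_j$. We may assume that strict inequalities between $\theta$-actions persist at $\sigma$ and $\tau$. The span of the generators of $\theta$-action at least $\theta a_i$ is then the common kernel of the functionals of the other generators. By the first paragraph, it is the same for $\sigma$ and $\tau$.

Hence $e_i^\tau$ is a combination of $\sigma$-generators of $\theta$-action at least $\theta a_i$. A path from one of these to $e_i^\sigma$ meets only generators $q^de_j^\sigma$ with $d+\theta a_j=\theta a_i$. Their denominators in \eqref{path} are $(a_i-a_j)(u-\theta z)$. So $\rho\in\R[u,z,(u-\theta z)^{-1}]$. By symmetry the same holds for $\rho^{-1}$, so $\rho$ is a constant times a power of $u-\theta z$. The exponent is $\deg e_i^\tau-\deg e_i^\sigma$, as claimed.
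\end{proof}

\begin{lemma}\label{chain}
For every slope $\tau$ and integer $k$, some path of arrows passes through all the generators $q^{-ka_j}e_j^\tau$, $0\le j\le n$. It meets them in increasing order of $j$ if $k<\tau$, and in decreasing order if $k>\tau$.
\end{lemma}

\begin{proof}
Choose a slope $\sigma$ on the other side of $k$ from $\tau$. Put $i=n$ if $k<\tau$, and $i=0$ if $k>\tau$. The weights at $p_n$ are negative and those at $p_0$ are positive. So by Lemma \ref{ratio}, $\varphi_i^\tau(e_i^\sigma)$ has a pole of order $n$ along $u=kz$. By \eqref{path}, some path ending at $e_i^\tau$ meets $n$ other generators whose eigenvalues agree with $a_iu$ at $u=kz$. There are only $n$ such generators, namely $q^{k(a_i-a_j)}e_j^\tau$ with $j\ne i$. Multiply the path by $q^{-ka_i}$. The order is determined by the actions $(\tau-k)a_j$.
\end{proof}

\begin{lemma}\label{window}
Let $\tau>0$ be a slope and $i<j$. Suppose that $e^\tau_i,\dots,e^\tau_j$ are the only generators with action in $[\tau a_i,\tau a_j]$. Then
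\[
\deg e^\tau_{l+1}\le\deg e^\tau_l+1\qquad(i\le l<j).
\]
If all these are equalities, then for each $k\ge1$ the function
\[
l\longmapsto\sum_{w\in W_l}\sgn(w)\,|w|^k\sum_{1\le m<\tau|w|}m^{-k}
\]
has degree at most $k$ on $\{i,\dots,j\}$.
\end{lemma}

\begin{proof}
Lemma \ref{chain}, applied to the integer $0$, gives arrows $e^\tau_l\to e^\tau_{l+1}$ for $i\le l<j$. The inequalities follow from \eqref{arrow}. Suppose they are equalities. Then these arrows have constant coefficients, and there are no other arrows among $e_i^\tau,\dots,e_j^\tau$. By \eqref{path}, $\varphi_l^\tau(e_i^\tau)$ is a nonzero constant times $u^{i-l}$ for $i\le l\le j$. It is zero for $l<i$.

Now let $\sigma>0$ be a very small slope. Then $\deg e_l^\sigma=l$, and the previous paragraph applies to $e_0^\sigma,\dots,e_n^\sigma$. Set $z=1$, write $\varphi=(\varphi_0^\sigma,\dots,\varphi_n^\sigma)$, and let $X$ be the diagonal matrix with entries $a_lu$. Thus $\varphi\circ\nabla=X\varphi$.

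We claim that $\varphi(\cH)$ lies in $\mathcal L=\Q[[u]][X]\,\varphi(e_0^\sigma)$. Consider $E=q^de_l^\sigma$. If $d>0$, then $\varphi(E)=0$. If $d=0$, use that $(X-a_lu)\varphi(e_l^\sigma)$ is a nonzero constant times $\varphi(e_{l+1}^\sigma)$ for $l<n$. If $d<0$, then $(X-\lambda(E))\varphi(E)\in\mathcal L$ by descending induction on the action. The determinant of $X-\lambda(E)$ is a unit of $\Q[[u]]$, so its inverse is a polynomial in $X$ over $\Q[[u]]$. This proves the claim.

Hence $\varphi(e_i^\tau)=f(X)\varphi(e_0^\sigma)$ for a polynomial $f$ over $\Q[[u]]$. The $l$-th entry of $\varphi(e_0^\sigma)$ is a nonzero constant times $u^{-l}$. So $f(a_lu)=0$ for $l<i$, and we can write $f(X)=g(X)\prod_{l<i}(X-a_lu)$. For $i\le l\le j$, Lemma \ref{ratio} gives
\[
g(a_lu)=\kappa_l\prod_{w\in W_l}\ \prod_{1\le m<\tau|w|}\Big(1-\frac{|w|u}{m}\Big)^{-\sgn w}
\]
with constants $\kappa_l\ne0$. Putting $u=0$ shows that they all equal the constant term $\kappa$ of $g$. Now $\log(g/\kappa)$ is a power series in $u$ and $X$. Therefore the coefficient of $u^k$ in $\log(g(a_lu)/\kappa)$ is a polynomial of degree at most $k$ in $a_l$. This coefficient is $1/k$ times the function in the statement.
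\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Take an arbitrary sequence of minimal actions in dimension $2n$, and fix a nonprincipal ultrafilter on $\mathbb N$. We regard the $a_i$ and the weights, listed in increasing order, as elements of the ultrapower ${}^*\Z\subset{}^*\R$. The previous sections apply term by term. Let $\cO\subset{}^*\R$ be the ring of finite elements, that is, those bounded by an ordinary real number. It is a convex subring of a real closed field, hence a henselian valuation ring, and its residue field is $\R$. We write $\alpha=O(\beta)$ if $\alpha\in\beta\cO$, and $\alpha\ll\beta$ if $\alpha/\beta$ is infinitesimal. We write $\alpha\approx\beta$ if $\alpha-\beta$ is infinitesimal.

Let $D_i=\{a_j-a_i: j\ne i\}$, and let $\cF$ be the union of all $W_i$ and $D_i$. The subgroup $\Gamma\subset{}^*\Z$ generated by $\cF$ is free of finite rank. For $r\ge0$ put $\Gamma_r=\{\gamma\in\Gamma:\gamma=O(r)\}$. Then $\Gamma/\Gamma_r$ is an ordered free abelian group.

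\begin{lemma}\label{kronecker}
For each homomorphism $\xi:\Gamma/\Gamma_r\to\R/\Z$ there is $\tau>0$ in ${}^*\R$ such that $\tau r\approx0$ and $\tau\gamma\approx\xi(\gamma)$ modulo ${}^*\Z$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Elements of different orders of magnitude are linearly independent, so only finitely many orders occur in $\Gamma$. Hence there is $T>0$ with $Tr\approx0$ and $T\gamma$ infinite for all $\gamma\in\Gamma\setminus\Gamma_r$. For such $\gamma$, the mean of $\exp(2\pi\sqrt{-1}\,\tau\gamma)$ over $0<\tau<T$ is infinitesimal. Lift a basis of $\Gamma/\Gamma_r$ to $\gamma_1,\dots,\gamma_s\in\Gamma$. By Weyl's criterion the curves $(\tau\gamma_1,\dots,\tau\gamma_s)$, $0<\tau<T$, equidistribute in $(\R/\Z)^s$ along the ultrafilter. So their distance to any given point tends to zero.
\end{proof}

\begin{lemma}\label{rays}
For each $i$, every ray of $\Gamma\otimes\Q$ contains as many elements of $W_i$ as of $D_i$.
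\end{lemma}

\begin{proof}
Let $\xi:\Gamma\to\R$ be a homomorphism that vanishes nowhere on $\cF$, and put $\iota_i=\#\{w\in W_i:\xi(w)<0\}$. We first show that
\begin{equation}\label{index}
\iota_i=\#\{\gamma\in D_i:\xi(\gamma)<0\}.
\end{equation}
After clearing denominators, Proposition \ref{basic}(3) is a cancellation among a bounded number of monomials. So it holds in the group ring of $\Gamma$, and we may replace each $w$ in it by $\xi(w)$. Letting $t\to0$ and $t\to\infty$, we see that $\iota$ takes the values $0$ and $n$.

Scale $\xi$ so that $|\xi|<1$ on $\cF$. Lemma \ref{kronecker} with $r=0$ gives a slope $\tau$ and a homomorphism $\kappa:\Gamma\to{}^*\Z$ with $\tau\gamma-\kappa(\gamma)\approx\xi(\gamma)$. Put $e_i'=q^{-\kappa(a_i)}e_i^\tau$. By \eqref{sum},
\[
\deg e_i'=\iota_i-\kappa(c),\qquad A(e_i')\approx\xi(a_i).
\]
By \eqref{arrow}, an arrow $e_i'\to q^de_j'$ has $d\ge0$ and $Nd+\iota_j\le\iota_i+1$. So if $\iota_j>\iota_i$, then $d=0$, $\iota_j=\iota_i+1$ and $\xi(a_j)>\xi(a_i)$.

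Forgetting powers of $q$ turns the arrows into a directed graph on $\{0,\dots,n\}$. It is strongly connected by Lemma \ref{chain}. A path from a vertex with $\iota=0$ to one with $\iota=n$ contains, for each $k<n$, an arrow from $\iota=k$ to $\iota=k+1$. As there are $n+1$ vertices, $\iota$ is a bijection onto $\{0,\dots,n\}$, and $\xi(a_i)$ increases with $\iota_i$. This proves \eqref{index}.

Let $L\subset\Gamma\otimes\Q$ be a line meeting $\cF$. Move $\xi$ across a generic point of $L^\perp$ in \eqref{index}. We find that
\begin{equation}\label{signed}
\sum_{w\in W_i\cap L}\sgn w=\sum_{\gamma\in D_i\cap L}\sgn\gamma .
\end{equation}
It remains to show that $\#(W_i\cap L)=\#(D_i\cap L)$. By descending induction, we may assume this for all lines of larger order of magnitude.

Fix $\gamma_0\in\cF\cap L$. Let $\cF'$ be the set of $\gamma\in\cF$ such that $\gamma_0$ divides $k\gamma$ in ${}^*\Z$ for some ordinary integer $k\ge1$, and let $m$ be the greatest common divisor of $\cF'$. Then $\gamma_0/m$ is an ordinary integer, so $\cF'$ is exactly the set of elements of $\cF$ divisible by $m$. It is a union of sets $\cF\cap L'$, where each line $L'$ is either $L$ or of larger order of magnitude.

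Let $P$ be the set of all $p_l$ with $a_l\equiv a_i\pmod m$, and let $p_j$ be its lowest point. Summing \eqref{signed} at $p_j$ over the lines $L'$ shows that at least $\#P-1$ weights at $p_j$ are divisible by $m$. So the component $Y$ of $M^{\Z_m}$ through $p_j$ has dimension $2e$ with $e\ge\#P-1$. It has at least $e+1$ fixed points, and they lie in $P$ by Proposition \ref{basic}(2). Hence $e=\#P-1$ and $p_i\in Y$. Thus $W_i$ and $D_i$ have equally many elements divisible by $m$. Subtracting the lines $L'\ne L$ finishes the proof.
\end{proof}

Lemma \ref{rays} will bound the volume. To bound the Chern classes we must control the interpolation in Lemma \ref{degree} when some levels are very close.

A \textit{cluster} is a subset $C\subset\{0,\dots,n\}$ with at least two elements such that its diameter $r_C=\max_{j,l\in C}|a_j-a_l|$ satisfies $r_C\ll|a_j-a_l|$ whenever $l\in C$ and $j\notin C$. Clusters are intervals, and the whole set is a cluster. The \textit{children} of $C$ are the classes of the relation $|a_j-a_l|\ll r_C$ on $C$. Each child is a singleton or a smaller cluster. By Lemma \ref{rays}, at each $l\in C$ exactly $\#C-1$ weights are $O(r_C)$. Among the other weights, the number of negative ones is the number of indices below $C$, and the number of positive ones is the number above $C$.

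For $b\in{}^*\R$ with $b\ge0$ and an ordinary integer $k\ge0$, define a function on $C$ by
\[
s^{C,b}_k(l)=\sum_{w\in W_l,\ |w|-b=O(r_C)}\sgn(w)\Big(\frac{|w|-b}{r_C}\Big)^k .
\]
Call $(b,k)$ \textit{admissible} for $C$ if $b\gg r_C$, or if $b=0$ and $k$ is odd.

\begin{lemma}\label{polynomial}
If $(b,k)$ is admissible, then $s_k^{C,b}$ has degree at most $k$ on $C$.
\end{lemma}

\begin{proof}
Write $r=r_C$. Among the numbers $|w|\gg r$ with $w\in W_l$, $l\in C$, choose a set $B$ of representatives modulo $O(r)$. For $b\in B$ put
\[
v_k^b(l)=\sum_{w\in W_l,\ |w|-b=O(r)}\sgn(w)|w|^k .
\]
It suffices to show that every $v_k^b$ has degree at most $k$. Indeed, the case $b\gg r$ of the lemma then follows from the binomial theorem. For the case $b=0$, subtract $\sum_{b\in B}v_k^b$ from $\sum_{w\in W_l}w^k$ and use Lemma \ref{degree}.

Let $\|\cdot\|$ be the distance to ${}^*\Z$. Call $\tau>0$ \textit{good} if $\tau r\approx0$ and $\|\tau\gamma\|\gg\tau r$ for all $\gamma\in\cF\setminus\Gamma_r$. A good $\tau$ is a slope for which $C$ satisfies the hypothesis of Lemma \ref{window}. If a weight satisfies $|w|-b=O(r)$ with $b\in B$, then $\lfloor\tau|w|\rfloor=\lfloor\tau b\rfloor$. Therefore
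\begin{equation}\label{gooddegree}
\deg e_l^\tau=l-\sum_{b\in B}v_0^b(l)\lfloor\tau b\rfloor\qquad(l\in C).
\end{equation}

\textit{The case $k=0$.} For $l,l+1\in C$ put $\epsilon_b=v_0^b(l+1)-v_0^b(l)$. The count of weights above gives $\sum\epsilon_b=0$, and \eqref{sum} gives $\sum\epsilon_bb=O(r)$. For good $\tau$, Lemma \ref{window} and \eqref{gooddegree} give
\[
0\le\sum_b\epsilon_b\lfloor\tau b\rfloor\approx-\sum_b\epsilon_b\{\tau b\},
\]
where braces denote the fractional part. For almost every $\xi$ in the torus $\operatorname{Hom}(\Gamma/\Gamma_r,\R/\Z)$, the number $\tau$ of Lemma \ref{kronecker} is good. So $\sum\epsilon_b\{\xi(b)\}\le0$ almost everywhere. The mean of this function is $\frac12\sum\epsilon_b=0$, so it vanishes almost everywhere. The Fourier coefficients of $\{\xi(b)\}$ are nonzero exactly at the multiples of $b$. If some $\epsilon_b$ were nonzero, the Fourier coefficient of the sum at the smallest such $b$ would be nonzero. Thus every $v_0^b$ is constant.

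\textit{The case $k\ge1$.} By \eqref{gooddegree}, the equality case of Lemma \ref{window} now applies to every good $\tau$. So
\begin{equation}\label{harmonic}
\sum_{b\in B}\Big(\sum_{1\le m<\tau b}m^{-k}\Big)v_k^b\quad\text{has degree at most }k .
\end{equation}
Fix $b\in B$, and let $b'$ be the maximum of $b/2$ and the elements of $B$ below $b$. Then $b-b'\gg r$. We claim that $J=(1/b,1/b')$ contains a good $\tau$. Choose $\eta>0$ with $r/b\ll\eta\ll(b-b')/b$. If $|\gamma|<b/4$ and $\gamma\notin\Gamma_r$, then $\|\tau\gamma\|=\tau|\gamma|\gg\tau r$ on $J$. If $|\gamma|\ge b/4$, the set of $\tau\in J$ with $\|\tau\gamma\|\le\eta$ has measure at most $2\eta|J|+16\eta/b\ll|J|$. As $\cF$ is finite, the claim follows.

For this $\tau$, the coefficient in \eqref{harmonic} is $1$ at $b$ and $0$ at all smaller elements of $B$. Descending induction on $b$ completes the proof.
\end{proof}

For $l\in C$ put $t_l=(a_l-a_{\min C})/r_C\in\cO$. A function on a subset $S\subset C$ is \textit{$C$-regular} if it has the form $l\mapsto f(t_l)$ with $f\in\cO[t]$. Dividing $f$ by $\prod_{l\in S}(t-t_l)$ shows that this holds exactly when the Lagrange interpolant lies in $\cO[t]$. If $j$ and $l$ lie in different children, then $t_j-t_l$ is a unit. So regularity can be checked on each child separately, by the Chinese remainder theorem.

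\begin{lemma}\label{odd}
If $(b,k)$ is admissible, then $s_k^{C,b}$ is $C$-regular.
\end{lemma}

\begin{proof}
We use induction on $\#C$. The values lie in $\cO$, which settles the children that are singletons. Let $C'$ be any other child and put $\rho=r_{C'}/r_C$. Group the absolute values of the weights modulo $O(r_{C'})$, using $b'=0$ to represent the zero class. By the binomial theorem, $s_k^{C,b}|_{C'}$ is an $\cO$-linear combination of functions $\rho^js_j^{C',b'}$ with $(b',j)$ admissible for $C'$. By induction and Lemma \ref{polynomial}, $s_j^{C',b'}$ is a polynomial over $\cO$ of degree at most $j$ in $(t-t_{\min C'})/\rho$. Hence $\rho^js_j^{C',b'}$ is $C$-regular.
\end{proof}

Floer degrees do not see a pair of opposite weights, and this is why the even power sums are missing from Lemma \ref{odd}. We recover them by working from the outer levels inwards. For $l\in C$ put
\[
F^C_l(y)=\prod_{w\in W_l,\ w=O(r_C)}\Big(y-\frac{w}{r_C}\Big)=\sum_kF^C_{l,k}\,y^{\#C-1-k}.
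\]

\begin{lemma}\label{regular}
For every cluster $C$, the coefficients of $F^C$ are $C$-regular.
\end{lemma}

\begin{proof}
For a child $C'$ of $C$, let $n_-$ and $n_+$ be the numbers of elements of $C$ below and above $C'$. List the children of the whole set in increasing order of $\min(n_-,n_+)$, and order each child recursively in the same way. This enumerates $\{0,\dots,n\}$. If $e=\min(n_-,n_+)$, then the lowest $e$ and the highest $e$ elements of $C$ lie in children listed before $C'$. So if $p\in C'$ and $S$ is the set of predecessors of $p$, then
\begin{equation}\label{order}
\#(S\cap C)\ge\#(S\cap C')+2\min(n_-,n_+).
\end{equation}
Assume inductively that $F^C$ is $C$-regular on $S\cap C$ for every cluster $C$. We show that $p$ can be added to $S$. Only the clusters containing $p$ need attention.

\textit{Divided differences.} Let $T\subset S\cap C$. Let $f$ be an $\cO$-valued function on $T\cup\{p\}$ which is $C$-regular on $T$, with Lagrange interpolant $f_T$ there. Put
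\[
\partial_Tf=\frac{f(p)-f_T(t_p)}{\prod_{l\in T}(t_p-t_l)} .
\]
Then $f$ is $C$-regular on $T\cup\{p\}$ if and only if $\partial_Tf\in\cO$. Modulo $\cO$, one may replace $f_T$ by any polynomial in $\cO[t]$ that agrees with $f$ on $T$. This gives
\begin{equation}\label{leibniz}
\partial_T(fg)\equiv(\partial_Tf)\,g(p)+f_T(t_p)\,\partial_Tg\pmod{\cO}.
\end{equation}
It also shows that, if $C'$ is the child containing $p$, then $\partial_{S\cap C'}f$ is a unit times $\partial_{S\cap C}f$ modulo $\cO$, with a unit independent of $f$. Put
\[
G^C=\partial_{S\cap C}F^C=\sum_kG_k^C\,y^{\#C-1-k},\qquad s_C=\#(S\cap C).
\]
We must show that every $G^C_k$ lies in $\cO$.

\textit{Passing to a child.} Suppose that $C'$ is a cluster, and put $\rho=r_{C'}/r_C$. For $l\in C'$ factor $F^C_l=P_lQ_l$ into monic polynomials, where $P_l$ collects the infinitesimal roots. By Lemma \ref{rays}, the coefficients of $P_l$ are $P_{l,k}=\rho^kF^{C'}_{l,k}$, and $Q_l$ has $n_-$ negative and $n_+$ positive roots. The $C$-regular functions on a nonempty subset of $C'$ form a finite local $\cO$-algebra, which is henselian. So by Hensel's lemma, $P$ and $Q$ are $C$-regular on any subset of $C'$ on which $F^C$ is. Rescaling the variable $t$ gives
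\begin{equation}\label{rescale}
\partial_{S\cap C'}P_k=\rho^{\,k-s_{C'}}G_k^{C'},
\end{equation}
where the left side is computed in the variable of $C$.

\textit{Going up.} We prove by induction on $\#C$ that
\begin{equation}\label{dominate}
G_k^C=O\Big(1+\sum_{j<s_C}|G_j^C|\Big)\quad\text{for all }k.
\end{equation}
We may assume that $\Lambda=\max_k|G_k^C|$ is infinite. Then $S\cap C'$ is nonempty, so $C'$ is a cluster and $G_0^C=0$. Denote reduction from $\cO$ to $\R$ by a bar, and consider the nonzero real rational function
\[
R(y)=\overline{\Lambda^{-1}G^C}(y)\,\big/\,\overline{F^C_p}(y).
\]

The coefficients of $U=F^C(y)/F^C(-y)$, expanded in powers of $1/y$, are polynomials in the odd power sums $s_k^{C,0}$. They are $C$-regular by Lemma \ref{odd}. So \eqref{leibniz} gives $G^C(y)\equiv G^C(-y)U_p(y)$ coefficientwise modulo $\cO$. Hence $R$ is even. Its nonzero poles are roots of $\overline{Q_p}$, so their total multiplicity is at most $2\min(n_-,n_+)$.

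Next apply \eqref{leibniz} to $F^C=PQ$ with $T=S\cap C'$. The polynomial $P_T(t_p)$ reduces to $y^{\#C'-1}$, so its resultant with $Q_p$ is a unit. Also $\deg\partial_TP<\deg P$ and $\deg\partial_TQ<\deg Q$. It follows that the coefficients of $\partial_TP$ and $\partial_TQ$ are $O(\Lambda)$. Up to a nonzero constant, we therefore have
\[
R=\sum_k\overline{\Lambda^{-1}\partial_TP_k}\;y^{-k}+\overline{\Lambda^{-1}\partial_TQ}\,\big/\,\overline{Q_p}.
\]
By \eqref{rescale}, $G_j^{C'}=O(\rho\Lambda)$ for $j<s_{C'}$. Using \eqref{dominate} for $C'$ and then \eqref{rescale} again, we get $\partial_TP_k=O(1+\rho\Lambda)$ for $k\ge s_{C'}$. Since $1+\rho\Lambda\ll\Lambda$, the pole of $R$ at zero has order less than $s_{C'}$.

By \eqref{order}, $R$ has fewer than $s_C$ poles in all. So it vanishes at infinity to order less than $s_C$. This order is the least $j$ with $\overline{\Lambda^{-1}G_j^C}\ne0$, which proves \eqref{dominate}.

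\textit{Going down.} Let $C$ be the whole set. By Lemma \ref{rays}, all weights are $O(r_C)$. By Lemma \ref{degree}, $l\mapsto F^C_{l,j}$ has degree at most $j$, so $G_j^C=0$ for $j<s_C$. Then \eqref{dominate} shows that all $G_k^C$ lie in $\cO$.

Now suppose that all $G_k^C$ lie in $\cO$ for some cluster $C$ containing $p$, and that the child $C'$ is a cluster. Then $F^C$, and hence $P$, is $C$-regular on $(S\cap C')\cup\{p\}$. By \eqref{rescale}, $G_j^{C'}\in\cO$ for $j<s_{C'}$. By \eqref{dominate}, all $G_k^{C'}$ lie in $\cO$. This covers every cluster containing $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that no constant works. Choose a sequence of actions whose $K$-th term violates the theorem with constant $K$, and apply this section to it.

By Lemma \ref{rays}, the weights can be labelled so that each $(a_j-a_i)/w_{ij}$ is an ordinary positive rational number. Then $\int_Mx^n\in\cO$ by \eqref{volume}. Let $C$ be the whole set. By Lemma \ref{degree}, $\gamma_k$ is the coefficient of $t^k$ in the Lagrange interpolant of $l\mapsto F^C_{l,k}$. So $\gamma_k\in\cO$ by Lemma \ref{regular}, and
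\[
\int_Mc_k(M)x^{n-k}=\gamma_k\int_Mx^n\in\cO .
\]
Thus a single constant works for all terms in some set belonging to the ultrafilter. That set is infinite, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
By Proposition \ref{basic}(1), $M$ is simply connected and its integral cohomology has one generator $g_k$ in each $H^{2k}(M;\Z)\cong\Z$, and nothing else. Write $x^k=m_kg_k$ with $m_k>0$. The $m_k$ determine the ring, and they divide $m_n=\int_Mx^n$. So Theorem \ref{main}(2) leaves finitely many rings. It also leaves finitely many values for the integers $\int_Mc_k(M)x^{n-k}$, hence finitely many Chern and Pontryagin classes.

Since $H^*(M;\Q)=\Q[x]/(x^{n+1})$, the manifold $M$ is formal. A closed simply connected formal manifold of dimension at least five is determined, up to finitely many diffeomorphism types, by its integral cohomology ring and rational Pontryagin classes \cite{Su,KT}. This settles $n\ge3$. For $n=1$ the manifold is a sphere, and for $n=2$ it is $\CP^2$ by \cite{Ka}.
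\end{proof}

\section{Examples}\label{examples}

The first example shows that Theorem \ref{main} covers infinite families of actions with arbitrarily close levels, relative to the length of the moment interval.

\begin{example}
Any integers $0=a_0<\dots<a_n$ define a minimal linear action on $\CP^n$, with $w_{ij}=a_j-a_i$. For odd $n\ge3$, a generic circle in a maximal torus of $\mathrm{SO}(n+2)$ acts minimally on the quadric in $\CP^{n+1}$. Here $w_{ij}=a_j-a_i$ for $i+j\ne n$, and $w_{ij}=(a_j-a_i)/2$ for $i+j=n$. Formula \eqref{volume} gives $\int_Mx^n=1$ and $2$, respectively.
\end{example}

The ratios in Theorem \ref{main}(1) cannot always be taken to be integers.

\begin{example}
The threefolds $V_5$ and $V_{22}$ have minimal actions with weights
\[
\{1,2,3\},\quad\{-1,1,m\},\quad\{-m,-1,1\},\quad\{-3,-2,-1\},
\]
where $m=4$ and $m=5$, respectively \cite{To,Mc}. The levels are $(0,1,5,6)$ and $(0,1,11,12)$, and \eqref{volume} gives $5$ and $22$. At $p_0$, neither $2$ nor $3$ divides $a_1$ or $a_2$. So no labelling makes all the ratios integral.
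\end{example}

Finally, minimality cannot be replaced by a mere bound on the number of fixed points.

\begin{example}
For $k\ge0$, let $M_k$ be the projectivization of the sum of a trivial line bundle and a line bundle of degree $k$ on $\CP^2$. It is toric, so it has a Hamiltonian circle action with six fixed points. In a suitable basis, the cubic form on $H^2(M_k;\Z)$ is $3s^2t+3kst^2+k^2t^3$, with discriminant $-27k^2$. Hence the $M_k$ have pairwise different homotopy types.
\end{example}

\end{document}
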